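\documentclass[reqno]{amsart}
\usepackage{amssymb, url, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title[Beyond Burgess' bounds]{Beyond Burgess' bounds in every interval, for almost all prime moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S_\chi(M,N)=\sum_{M<n\leq M+N}\chi(n)$, where $\chi$ is a non-principal character modulo a prime $p$. Burgess' estimate $S_\chi(M,N)\ll N^{1/2}p^{3/16+\varepsilon}$ is uniform in $M$. We improve it by a power of $p$, keeping the uniformity in $M$, for almost all primes. For the Legendre symbol we replace $3/16$ by $3/16-1/104$ for all $N$. For all characters simultaneously we save a power once $N\geq p^{15/32+\varepsilon}$, and we reach the Weyl exponent $1/6$ once $N\geq p^{49/96}$.
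\end{abstract}
\maketitle

\section{Introduction and statement of results}

Let $\chi$ be a non-principal Dirichlet character modulo an odd prime $p$. For integers $M$ and $N\geq 1$, write
$$S_\chi(M,N)=\sum_{M<n\leq M+N}\chi(n),\qquad S_\chi^*(N)=\max_{M\in\mathbb Z}\ \max_{1\leq N'\leq N}|S_\chi(M,N')|.$$
The two classical estimates for $S^*_\chi(N)$ are the P\'olya--Vinogradov inequality $S^*_\chi(N)\ll\sqrt p\log p$ and the bounds of Burgess \cite{Burgess62,Burgess63},
\begin{equation}\label{burgess}
S_\chi^*(N)\ll_r N^{1-1/r}p^{(r+1)/(4r^2)}\log p\qquad(r\geq2).
\end{equation}
The case $r=2$ reads $S^*_\chi(N)\ll N^{1/2}p^{3/16}\log p$.

The logarithm in \eqref{burgess} was lowered in \cite{FI,KSY,BMT}, and Kerr, Punch and Trudgian \cite{KPT} have now disposed of it, stating their result for $M=0$. When $M=0$ one can also lower the power of $p$ by means of $L$-functions. The Weyl bound of Conrey and Iwaniec \cite{CI} and of Petrow and Young \cite{PY} gives $S_\chi(0,N)\ll N^{1/2}p^{1/6+\varepsilon}$ after smoothing, and the zero-free half-plane in \cite{OAI} gives cancellation for $N\geq p^{\varepsilon}$. These arguments do not carry over to an interval in general position.

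Averaging over $p$ is another way to go further. Konyagin and Shparlinski \cite{KS} and Munsch, Shparlinski, Sun and Xiao \cite{MSSX} treat very short intervals for almost all $p$, but their interval is fixed before the prime is chosen. Montgomery and Vaughan \cite{MV} allow the worst interval for each modulus, with no restriction on its length, so their bounds are of size $\sqrt p$.

We allow the worst interval of a given length for each prime, and save a power of $p$ over \eqref{burgess}. A statement is said to hold for \emph{almost all} primes if, for some $\delta>0$, it fails for only $O(X^{1-\delta})$ primes $p\leq X$. Exceptional sets and implied constants may depend on the parameters $\varepsilon$, $\eta$ and $k$, but never on $\chi$, $M$ or $N$.

\begin{theorem}\label{th1}
Let $\varepsilon>0$. For almost all primes $p$, every non-principal character $\chi$ modulo $p$ satisfies
\begin{equation}\label{weyl}
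S^*_\chi(N)\ll\left(N^{1/2}p^{1/6}+p^{27/64}\right)p^\varepsilon
\end{equation}
for all $N\geq1$. For each fixed integer $k\geq4$, the same is true of the bound
\begin{equation}\label{long}
S^*_\chi(N)\ll\left(N^{1/2}p^{\frac1{2k}}+p^{\frac12-\frac{k-2}{2(k^2-1)}}\right)p^\varepsilon.
\end{equation}
\end{theorem}

\begin{remark}
The bound \eqref{weyl} saves a power over \eqref{burgess} when $N=p^\theta$ with $\theta>15/32$. For $N\geq p^{49/96}$ it is the Weyl bound $N^{1/2}p^{1/6+\varepsilon}$, now valid at every starting point.
\end{remark}

We also save a power over P\'olya--Vinogradov on every interval that is shorter than $p$ by a power.

\begin{corollary}\label{cor}
Let $0<\eta\leq1/2$. For almost all primes $p$, every non-principal $\chi$ modulo $p$ satisfies $S^*_\chi(N)\ll p^{1/2-\eta/10}$ for all $N\leq p^{1-\eta}$.
\end{corollary}
\begin{proof}
Take $k=\lceil 2/\eta\rceil\geq4$ in \eqref{long}. Then $N^{1/2}p^{1/2k}\leq p^{1/2-\eta/4}$. Since $\eta<2/(k-1)$, we also have
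$$\frac{k-2}{2(k^2-1)}>\frac{\eta(k-2)}{4(k+1)}\geq\frac{\eta}{10}.$$
It remains to choose $\varepsilon$ small enough.
\end{proof}

For the Legendre symbol, which we denote by $\chi_p$, we can lower the exponent $3/16$ with no condition on $N$.

\begin{theorem}\label{th2}
Let $\varepsilon>0$. For almost all primes $p$ we have, for all $N\geq1$,
\begin{equation}\label{sub}
S^*_{\chi_p}(N)\ll N^{1/2}p^{\frac3{16}-\frac1{104}+\varepsilon}
\end{equation}
and
\begin{equation}\label{quarter}
S^*_{\chi_p}(N)\ll\left((pN)^{1/4}+p^{245/624}\right)p^\varepsilon.
\end{equation}
\end{theorem}

\begin{remark}
The bound \eqref{sub} saves a power over \eqref{burgess}, for every $r$, when $N=p^\theta$ with $\theta>125/312=0.4006\ldots$. For intervals of length $\sqrt p$, Burgess gives the exponent $0.4375$, Theorem \ref{th1} gives $0.4218\ldots$, and Theorem \ref{th2} gives $0.3926\ldots$.
\end{remark}

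These results fall short of what one would most like to have. They do not cover every prime, and they do not lower the length $p^{1/4}$ at which cancellation is first known.

Theorem \ref{th1} starts from P\'olya's Fourier expansion, as do \cite{MV} and Harper's work on moving intervals \cite{Harper}. We then group the primes according to the position $M/p$ of a bad interval. Within a group, all the bad characters make the same Dirichlet polynomial large, so the Hal\'asz--Montgomery method applies. For \eqref{sub} we return to Burgess' argument, in which Weil's bound limits the shifts to length $p^{1/4}$. The complete sums in the fourth moment are Frobenius traces of elliptic curves over $\mathbb Q$. A zero-density estimate shows that they cancel as $p$ varies, which permits shifts of length $p^{15/52}$.

We collect lemmas in \S\ref{prelim}, prove Theorem \ref{th1} in \S\ref{all}, and prove Theorem \ref{th2} in \S\ref{real}. In \S\ref{future} we discuss what limits the method.

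\section{Preliminary lemmas}\label{prelim}

We write $e(t)=e^{2\pi it}$, and $h\sim H$ for $H\leq h<2H$. The letter $H$ always denotes a power of two. Put
$$D_\chi(H)=\sup_{\alpha\in\mathbb R}\Big|\sum_{h\sim H}\chi(h)e(\alpha h)\Big|,$$
and note that $D_{\overline\chi}(H)=D_\chi(H)$. Our first lemma converts bounds for $D_\chi$ into bounds for $S^*_\chi$.

\begin{lemma}\label{fourier}
Let $k\geq2$, $\lambda\in\{0,1\}$ and $Z>0$. Suppose that
\begin{equation}\label{hyp}
D_\chi(H)\leq ZH^{1/2}\left(p^\lambda H^{1-\lambda}+H^{k+1}/p\right)^{1/2k}
\end{equation}
for every $H<p/2$. Then, for all positive integers $N$ and $N_0$,
$$S^*_\chi(N)\ll S^*_\chi(N_0)+Z(\log p)^2\left(N^{\frac12-\frac{1-\lambda}{2k}}p^{\frac1{2k}}+p^{\frac12}N_0^{-\frac1{2k}}\right).$$
\end{lemma}
\begin{proof}
The right side increases with $N$, so it is enough to bound $S_\chi(M,N)$. For $0\leq j<N_0$ we have $|S_\chi(M+j,N)-S_\chi(M,N)|\leq2S^*_\chi(N_0)$. Put $G_K(h)=\sum_{0\leq n<K}e(hn/p)$. Expanding $\chi$ in additive characters gives
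$$\frac1{N_0}\sum_{0\leq j<N_0}S_\chi(M+j,N)=\frac1{\tau(\overline\chi)N_0}\sum_{0<|h|<p/2}\overline\chi(h)\,e\Big(\frac{h(M+1)}p\Big)G_N(h)G_{N_0}(h),$$
where the Gauss sum $\tau(\overline\chi)$ has modulus $\sqrt p$. We consider the terms with $h\sim H$ and $h<p/2$; negative $h$ are handled in the same way.

Let $J$ be a subinterval of $[H,2H)$. On the integers, its indicator function equals $\int_0^1\phi(\beta)e(\beta h)\,d\beta$ with $\int_0^1|\phi|\ll\log p$. Hence
$$\sum_{h\in J}\overline\chi(h)e(\alpha h)\ll D_\chi(H)\log p$$
uniformly in $\alpha$ and $J$. Now $G_K(h)$ is a sum of $K$ exponentials. It is also a difference of two exponentials multiplied by $(1-e(h/p))^{-1}$, a function whose size and total variation in our range are $O(p/H)$. We use the first description if $K\leq p/H$ and the second otherwise. Partial summation then yields
$$S_\chi(M,N)\ll S^*_\chi(N_0)+\frac{\log p}{\sqrt p}\sum_{H<p/2}\min\Big(N,\frac pH\Big)\min\Big(1,\frac p{HN_0}\Big)D_\chi(H).$$

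Let $\gamma=\frac12+\frac{1-\lambda}{2k}$. By \eqref{hyp},
$$D_\chi(H)\leq ZH^\gamma p^{\lambda/2k}+ZH(H/p)^{1/2k}.$$
For the first term we bound the product of the two minima by $N^{1-\gamma}(p/H)^\gamma$. For the second we bound it by $(p/H)(p/HN_0)^{1/2k}$. There are $O(\log p)$ values of $H$, and the lemma follows.
\end{proof}

The supremum in $D_\chi(H)$ can be restricted to $O(H)$ points that do not depend on the modulus. For an integer $k\geq2$ define
$$c_n(\alpha)=\sum_{\substack{h_1\cdots h_k=n\\ h_1,\dots,h_k\sim H}}e\big(\alpha(h_1+\dots+h_k)\big).$$
These coefficients are supported on $n\leq(2H)^k$ and are bounded in modulus by the divisor function $d_k(n)$.

\begin{lemma}\label{net}
We have
$$D_\chi(H)^k\leq2^k\max_{0\leq j<16H}\Big|\sum_nc_n\Big(\frac j{16H}\Big)\chi(n)\Big|.$$
\end{lemma}
\begin{proof}
Let $F(\alpha)=\sum_{h\sim H}\chi(h)e(\alpha h)$. Bernstein's inequality gives $|F'|\leq4\pi HD_\chi(H)$. Modulo $1$, a point where $|F|$ is largest lies within $1/32H$ of some $j/16H$. For this $j$ we have $|F(j/16H)|\geq(1-\pi/8)D_\chi(H)\geq D_\chi(H)/2$. Now take $k$th powers.
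\end{proof}

The next lemma is a standard instance of the Hal\'asz--Montgomery method \cite{Mont}. We include the short proof.

\begin{lemma}\label{halasz}
There is an absolute constant $C_0$ with the following property. Let $X\geq2$, and let $\chi_1,\dots,\chi_R$ be non-principal characters to distinct prime moduli $p_i\sim X$. Suppose that $\sum_{n\leq L}|c_n|^2\leq G$ and that $|\sum_{n\leq L}c_n\chi_i(n)|\geq V>0$ for each $i$. If $V^2\geq C_0GX\log X$, then $R\leq2GL/V^2$.
\end{lemma}
\begin{proof}
For suitable $\omega_i$ of modulus one, $RV\leq\sum_{n\leq L}c_n\sum_i\omega_i\chi_i(n)$. If $i\neq j$, then $\chi_i\overline{\chi_j}$ is non-principal modulo $p_ip_j<4X^2$. The Cauchy--Schwarz and P\'olya--Vinogradov inequalities therefore give
$$R^2V^2\leq G\sum_{i,j}\Big|\sum_{n\leq L}\chi_i\overline{\chi_j}(n)\Big|\leq GRL+O(GR^2X\log X).$$
The last term is at most $R^2V^2/2$ if $C_0$ is large enough.
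\end{proof}

We also need Burgess' argument for $r=2$, with the fourth moment left as a hypothesis. Our proof follows \cite[Theorem 12.6]{IK}.

\begin{lemma}\label{shift}
Let $1\leq B\leq p^{1/3}$ be an integer, let $Z\geq1$, and suppose that
$$\sum_{x\bmod p}\Big|\sum_{1\leq b\leq B}\chi(x+b)\Big|^4\leq Z^4pB^2.$$
Then $S^*_\chi(N)\ll ZN^{1/2}(p/B)^{1/4}\log p$ for all $N\geq1$.
\end{lemma}
\begin{proof}
Put $W=Z(p/B)^{1/4}\log p$. We show by induction on $N$ that $|S_\chi(M,N)|\leq CN^{1/2}W$ for all $M$, where $C$ is a large absolute constant. For $N\leq32B$ this is trivial, since $W\geq B^{1/2}$. For $N\geq\sqrt{pB}$ it follows from P\'olya--Vinogradov.

In the remaining range let $A=\lfloor N/16B\rfloor$. Then $A\geq N/32B$ and $AN<p/16$. Let $\nu(x)$ count the pairs $(a,n)$ with $1\leq a\leq A$, $M<n\leq M+N$ and $ax\equiv n\pmod p$. Shifting the interval by $ab$, and averaging over $a\leq A$ and $b\leq B$, we obtain
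\begin{equation}\label{ab}
|S_\chi(M,N)|\leq2S^*_\chi(AB)+\frac1{AB}\sum_{x\bmod p}\nu(x)\Big|\sum_{1\leq b\leq B}\chi(x+b)\Big|.
\end{equation}
As $AB\leq N/16$, the first term is at most $\frac12CN^{1/2}W$ by the inductive hypothesis.

Clearly $\sum_x\nu(x)=AN$. For fixed $a_1,a_2\leq A$, the integer $a_1n_2-a_2n_1$ lies in an interval of length $2AN<p$, which contains at most one multiple of $p$. So there are $O(N\gcd(a_1,a_2)/\max(a_1,a_2))$ pairs $(n_1,n_2)$ with $a_1n_2\equiv a_2n_1\pmod p$. Summing gives $\sum_x\nu(x)^2\ll AN\log p$. By H\"older's inequality, the second term in \eqref{ab} is
$$\ll\frac1{AB}(AN)^{1/2}(AN\log p)^{1/4}(Z^4pB^2)^{1/4}\ll N^{1/2}W.$$
This closes the induction when $C$ is large.
\end{proof}

Finally, we quote two deeper results. The first follows from \cite[Corollary 2]{HB}, since there are $O(L\log 2L)$ pairs $n_1,n_2\leq L$ whose product is a square.

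\begin{lemma}[Heath-Brown]\label{sieve}
For $X,L\geq1$, $\varepsilon>0$ and complex numbers $c_n$,
$$\sum_{p\sim X}\Big|\sum_{n\leq L}c_n\chi_p(n)\Big|^2\ll_\varepsilon(XL)^\varepsilon(X+L)L\max_{n\leq L}|c_n|^2.$$
\end{lemma}

The second is \cite[Theorem 2]{KM}. We normalise $L$-functions to have critical line $\Re s=1/2$, and let $N(f;\sigma,T)$ count the zeros $\rho$ of $L(s,f)$ with $\Re\rho\geq\sigma$ and $|\Im\rho|\leq T$.

\begin{lemma}[Kowalski and Michel]\label{density}
For $q\geq1$, let $\mathcal F(q)$ be a set of $O(q^d)$ cuspidal automorphic representations of $\mathrm{GL}_n/\mathbb Q$, each of conductor at most $q^A$. Suppose that they all satisfy the Ramanujan--Petersson conjecture at the finite places and have the same component at infinity. Let $c_0>5nA/2+d$. Then there is a constant $K$ such that, for $3/4\leq\sigma\leq1$ and $T\geq2$,
$$\sum_{f\in\mathcal F(q)}N(f;\sigma,T)\ll T^Kq^{c_0(1-\sigma)/(2\sigma-1)}.$$
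\end{lemma}

\section{The Weyl exponent in every interval}\label{all}

We now prove Theorem \ref{th1}. Fix $k\geq3$ and a small $\eta>0$, and let $X$ be large. For $H<X$ define $V>0$ by
$$V^2=X^{2\eta}H^k\left(X+H^{k+1}/X\right).$$
Fix $H$ and one of the points $\alpha=j/16H$ in Lemma \ref{net}. Call a prime $p\sim X$ \emph{bad} for $(H,\alpha)$ if some non-principal $\chi$ modulo $p$ has $|\sum_nc_n(\alpha)\chi(n)|\geq V$. Choose one such character for each bad prime.

The coefficients $c_n(\alpha)$ are the same for all these primes. We may therefore apply Lemma \ref{halasz} with
$$L=(2H)^k,\qquad G=\sum_{n\leq L}d_k(n)^2\ll H^k(\log X)^{k^2}.$$
Its hypothesis holds because $V^2\geq X^{1+2\eta}H^k$. Since also $V^2\geq X^{2\eta-1}H^{2k+1}$, the number of primes that are bad for $(H,\alpha)$ is
$$\ll\frac{H^{2k}(\log X)^{k^2}}{V^2}\leq\frac{X^{1-2\eta}(\log X)^{k^2}}H.$$
There are $16H$ choices of $\alpha$ and $O(\log X)$ choices of $H$. Hence only $O(X^{1-\eta})$ primes $p\sim X$ are bad for any pair.

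For the other primes, Lemma \ref{net} shows that every non-principal character satisfies \eqref{hyp} with $\lambda=1$ and $Z\ll X^{\eta/k}$. Let $X$ run over the powers of two, and take $\eta$ small in terms of $\varepsilon$. By Lemma \ref{fourier}, for almost all $p$ we have
\begin{equation}\label{step}
S^*_\chi(N)\ll S^*_\chi(N_0)+\left(N^{1/2}p^{1/2k}+p^{1/2}N_0^{-1/2k}\right)p^\varepsilon
\end{equation}
for all non-principal $\chi$ and all $N,N_0\geq1$.

For $k=3$ take $N_0=\lceil p^{15/32}\rceil$. Then $p^{1/2}N_0^{-1/6}\leq p^{27/64}$, and \eqref{burgess} with $r=2$ gives $S^*_\chi(N_0)\ll p^{27/64}\log p$. This proves \eqref{weyl}.

For \eqref{long} we use induction on $k$. Put $e_3=27/64$, and $e_k=\frac12-\frac{k-2}{2(k^2-1)}$ for $k\geq4$. This sequence is increasing, as $e_4=13/30>27/64$. Given $k\geq4$, take $N_0=\lceil p^{k(k-2)/(k^2-1)}\rceil$. Then
$$p^{1/2}N_0^{-1/2k}\leq p^{e_k},\qquad N_0^{1/2}p^{1/(2k-2)}\ll p^{e_k}.$$
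The bound for $k-1$ now gives $S^*_\chi(N_0)\ll(p^{e_k}+p^{e_{k-1}})p^\varepsilon\ll p^{e_k+\varepsilon}$ for almost all $p$. Inserting this in \eqref{step} proves \eqref{long}. \qed

\section{Sub-Burgess for the Legendre symbol}\label{real}

Write
$$\mathcal M_p(B)=\sum_{x\bmod p}\Big(\sum_{1\leq b\leq B}\chi_p(x+b)\Big)^4.$$
As in Davenport and Erd\H os \cite{DE}, Weil's bound gives $\mathcal M_p(B)\ll pB^2+\sqrt pB^4$. This is $O(pB^2)$ only for $B\ll p^{1/4}$. Our aim is to pass that point on average over $p$.

Let $\mathcal C$ be the set of triples $c=(c_1,c_2,c_3)$ of distinct non-zero integers with $|c_i|<B$. To such a triple attach
$$u=c_3(c_1-c_2),\qquad v=c_2(c_1-c_3),\qquad E_c\colon y^2=x(x+u)(x+v).$$
Since $u-v=c_1(c_3-c_2)$, this is an elliptic curve over $\mathbb Q$ with good reduction at every prime $p>2B$. By the modularity theorem \cite{BCDT} it corresponds to a newform $f_c$ of weight two. Let $m(f)$ be the number of $c\in\mathcal C$ with $f_c=f$.

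\begin{lemma}\label{family}
Each $E_c$ has conductor $O(B^6)$, and $\sum_fm(f)^2\ll B^{3+\varepsilon}$.
\end{lemma}
\begin{proof}
Suppose that a prime $\ell\geq5$ divides $uv(u-v)$. If it divides only one of the three factors, the reduction at $\ell$ is multiplicative. Otherwise it divides all three, and its exponent in the conductor is at most $2$. The exponents of $2$ and $3$ are at most $8$ and $5$. So the conductor is $O(|uv(u-v)|)=O(B^6)$.

Curves with the same newform are isogenous over $\mathbb Q$ by \cite{Faltings}, and an isogeny class contains at most eight $\mathbb Q$-isomorphism classes by \cite{Kenku}. By Cauchy--Schwarz, $\sum_fm(f)^2$ is at most eight times the number of pairs $(c,c')$ with $E_c\cong E_{c'}$ over $\mathbb Q$.

Let $d(c)$ be the largest integer whose square divides $\gcd(u,v)$. By symmetry it suffices to count the pairs with $d(c')\leq d(c)$. An isomorphism acts by $x\mapsto t^2x+s$, with $t,s\in\mathbb Q$, and matches the roots of the two cubics. Thus $(u',v')$ is $t^2$ times one of the six pairs $(x_i-x_j,x_i-x_l)$ formed by ordering the roots of $x(x+u)(x+v)$. Each of these pairs has the same greatest common divisor as $(u,v)$. Hence $\gcd(u',v')=t^2\gcd(u,v)$, which forces $|t|=d(c')/d(c)$.

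Given $c$, there are therefore at most $6d(c)$ possibilities for $(u',v')$. Each arises from $O(B^\varepsilon)$ triples $c'$, since $c_3'\mid u'$ and $c_2'\mid v'$, and these two divisors determine $c_1'$.

It remains to show that $\sum_cd(c)\ll B^{3+\varepsilon}$. Fix $c_3$ and $g=c_1-c_2$, in $O(B^2)$ ways. This fixes $u\neq0$, and $v=c_2(c_2+g-c_3)$ is a product of two non-zero integers of size less than $2B$. We have
$$d(c)\leq\gcd(u,v)^{1/2}\leq\gcd(u,c_2)+\gcd(u,c_2+g-c_3).$$
Since $\sum_{0<|n|\leq2B}\gcd(u,n)\leq4Bd_2(|u|)$, the sum over $c_2$ is $O(B^{1+\varepsilon})$, as required.
\end{proof}

For the rest of this section let $X$ be large and $B=\lfloor X^{15/52}\rfloor$. Fix a smooth function $w\geq0$, supported on $[1/2,3]$, with $w\geq1$ on $[1,2]$. Put $a_p(E_c)=p+1-\#E_c(\mathbb F_p)$ and
$$P_c=\sum_pw(p/X)\,\frac{a_p(E_c)\log p}{\sqrt p}.$$
Hasse's bound gives $P_c\ll X$. On average over $c$ we can save $X^{1/13}$.

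\begin{lemma}\label{traces}
We have $\sum_{c\in\mathcal C}|P_c|\ll B^3X^{12/13+\varepsilon}$.
\end{lemma}
\begin{proof}
Let $\widetilde w$ be the Mellin transform of $w$. The explicit formula \cite[Theorem 5.11]{IK}, with the higher prime powers estimated by Hasse's bound, gives
$$P_c=-\sum_\rho\widetilde w(\rho)X^\rho+O(X^{1/2}\log X),$$
where $\rho$ runs over the non-trivial zeros of $L(s,f_c)$. There are $O(\log(X(|t|+2)))$ zeros with $|\Im\rho-t|\leq1$, by \cite[Proposition 5.7]{IK}. Also $\widetilde w$ decays faster than any power in the critical strip.

Let $T=X^\eta$, where $\eta>0$ is small. The zeros with $|\Im\rho|>T$ contribute $O(1)$, and those with $\Re\rho\leq12/13$ contribute $O(X^{12/13}\log X)$. Dividing the rest into vertical strips of width $1/\log X$, we find that
\begin{equation}\label{zeros}
\sum_{c\in\mathcal C}|P_c|\ll(\log X)\Big(B^3X^{12/13}+\max_{12/13\leq\sigma\leq1}X^\sigma\sum_fm(f)N(f;\sigma,T)\Big).
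\end{equation}

The forms $f_c$ all have weight two and trivial character, and they satisfy the Ramanujan--Petersson conjecture. By Lemma \ref{family} we may apply Lemma \ref{density} to the set of these forms, with $q$ a constant multiple of $B$ and with $n=2$, $A=6$, $d=3$. Thus $c_0=33+\eta$ is admissible. For each form we also have $N(f;\sigma,T)\ll T\log X$. Cauchy--Schwarz and Lemma \ref{family} now give
$$X^\sigma\sum_fm(f)N(f;\sigma,T)\ll X^{O(\eta)}\cdot X^\sigma B^{\frac32+\frac{33}2\cdot\frac{1-\sigma}{2\sigma-1}}.$$
Apart from the factor $X^{O(\eta)}$, the logarithm of the right side is convex in $\sigma$. Its maximum on $[12/13,1]$ is therefore attained at an endpoint. The values there are $B^3X^{12/13}$ and $B^{3/2}X$, and the first is the larger. The lemma follows from \eqref{zeros} on taking $\eta$ small.
\end{proof}

\begin{lemma}\label{moment}
We have $\sum_{p\sim X}\mathcal M_p(B)\ll X^{2+\varepsilon}B^2$.
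\end{lemma}
\begin{proof}
Let $X/2\leq p\leq3X$. We expand $\mathcal M_p(B)$ as the sum, over $b\in\{1,\dots,B\}^4$, of
$$K_p(b)=\sum_{x\bmod p}\chi_p\big((x+b_1)(x+b_2)(x+b_3)(x+b_4)\big).$$
There are at most $3B^2$ tuples whose entries are equal in pairs, and each contributes at most $p$. For any other tuple with a repeated entry, the quartic is a square times a separable quadratic, so $|K_p(b)|\leq2$.

Suppose that the $b_i$ are distinct, and put $c_i=b_i-b_4$ for $i\leq3$. Then $c\in\mathcal C$, and each $c$ arises from at most $B$ tuples. Substituting $x=-b_4+1/z$, and then $y=c_1c_2c_3z$, we get
\begin{align*}
K_p(b)&=-1+\sum_{z\bmod p}\chi_p\big((1+c_1z)(1+c_2z)(1+c_3z)\big)\\
&=-1+\sum_{y\bmod p}\chi_p\big((y+c_2c_3)(y+c_1c_3)(y+c_1c_2)\big)=-1-a_p(E_c).
\end{align*}
The last step is the translation $y\mapsto y-c_2c_3$. Since $\mathcal M_p(B)\geq0$, it follows that
$$\frac1{\sqrt X}\sum_{p\sim X}\mathcal M_p(B)\ll\sum_pw(p/X)\frac{\log p}{\sqrt p}\mathcal M_p(B)\ll X^{3/2}B^2+X^{1/2}B^4+B\sum_{c\in\mathcal C}|P_c|.$$
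Now apply Lemma \ref{traces}, and note that $B^2X^{12/13}\leq X^{15/26+12/13}=X^{3/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Let $\eta>0$ be small. By Lemma \ref{moment}, all but $O(X^{1-\eta})$ primes $p\sim X$ satisfy $\mathcal M_p(B)\leq X^{2\eta}pB^2$. As $15/52<1/3$, Lemma \ref{shift} applies to these primes with $Z=X^{\eta/2}$. We have
$$(p/B)^{1/4}\ll p^{37/208}=p^{3/16-1/104},$$
so \eqref{sub} follows on letting $X$ run over the powers of two.

For \eqref{quarter}, we use Lemma \ref{net} with $k=2$ and apply Lemma \ref{sieve} at each of the $16H$ points. For $H<X$ this gives
$$\sum_{p\sim X}D_{\chi_p}(H)^4\ll X^{\eta/2}H^3(X+H^2).$$
Hence, for all but $O(X^{1-\eta})$ primes $p\sim X$, we have
$$D_{\chi_p}(H)^4\leq X^{2\eta}H^2(H+H^3/X)$$
for every $H<X$. This is \eqref{hyp} with $k=2$, $\lambda=0$ and $Z\ll X^{\eta/2}$. By Lemma \ref{fourier} and \eqref{sub}, for almost all $p$,
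$$S^*_{\chi_p}(N)\ll\left(N_0^{1/2}p^{37/208}+(pN)^{1/4}+p^{1/2}N_0^{-1/4}\right)p^\varepsilon.$$
With $N_0=\lceil p^{67/156}\rceil$, the first and third terms are both $O(p^{245/624})$.
\end{proof}

\section{Potential improvements}\label{future}

First, Theorem \ref{th1} comes close to lowering $3/16$ for all characters and all lengths. Write $N=p^\theta$. The case $r=3$ of \eqref{burgess} already beats $N^{1/2}p^{3/16}$ for $\theta<11/24$, and \eqref{weyl} does so for $\theta>15/32$. Only a range of width $1/96$ remains. There our argument would need a power $k$ strictly between $2$ and $3$.

Second, the saving $1/104$ comes from the constant $33$ supplied by Lemma \ref{density}. Any finite constant would give some saving, and a density estimate adapted to the curves $E_c$ should give more. If $12/13$ could be replaced by $5/6$ in Lemma \ref{traces}, with $B=\lfloor X^{1/3}\rfloor$, then \eqref{sub} would hold with the Weyl exponent.

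Third, for $r\geq3$ the complete sums in Burgess' argument come from hyperelliptic curves of genus up to $r-1$. The proof of Lemma \ref{traces} uses analytic properties of their $L$-functions that are not known in general. This is why we obtain nothing new for intervals of length near $p^{1/4}$.

Finally, both proofs draw all of their saving from the average over $p$. A corresponding improvement for every prime will need a different idea.

\end{document}
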